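\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\opL}{\mathbf{L}}
\newcommand{\opP}{\mathbf{P}}
\newcommand{\opR}{\mathbf{R}}
\newcommand{\opZ}{\mathbf{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Inelasticity of soliton collisions for NLKG]{Inelasticity of soliton collisions for the nonlinear Klein-Gordon equation}
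\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
For the focusing Klein-Gordon equation in $\R^{1+d}$, $d\ge 2$, with any energy subcritical power, we prove that the collision of two ground states never produces a pure multi-soliton, whatever their speeds, signs and impact parameter. For $2<p\le 3$, we also exclude pure collisions of any number of arbitrary bound states whose velocities lie in a hyperplane. In these cases, the multi-solitary waves constructed by C\^ote and Mu\~noz and by C\^ote and Martel are multi-solitary waves in one direction of time only.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with collisions of solitary waves for the equation
\begin{equation*}\label{NLKG}\tag{NLKG}
\partial_{tt}u-\Delta u+u-f(u)=0,\quad u(t,x)\in\R,\quad (t,x)\in\R\times\R^d,
\end{equation*}
where, throughout,
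\[
d\ge2,\quad f(u)=|u|^{p-1}u,\quad 1<p<\frac{d+2}{d-2}\quad(p>1\text{ if }d=2).
\]
Solutions are understood in the energy space: $U=(u,\partial_tu)$ is continuous in time with values in $H^1\times L^2$. We refer to Ginibre-Velo \cite{GV} for the Cauchy theory. Energy and momentum are conserved.

A \emph{bound state} is a nonzero solution $q\in H^1(\R^d)$ of $-\Delta q+q=f(q)$. It is of class $C^2$, and it follows from standard decay estimates (see \cite{Ca}) and $q=(1-\Delta)^{-1}f(q)$ that
\begin{equation}\label{decay}
|q(x)|+|\nabla q(x)|+|\nabla^2q(x)|\le Ce^{-|x|}.
\end{equation}
We denote its energy by $\mathcal W(q)>0$. The bound states of least energy are the \emph{ground states}. They are the translates of $\pm Q$, where $Q$ is positive and radial \cite{BL,K}. The operator $-\Delta+1-f'(Q)$ has exactly one negative eigenvalue, which is simple, with a radial eigenfunction \cite{We}. There are infinitely many other bound states \cite{BL}, and we use no spectral information on them.

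For a velocity $\beta\in\R^d$, $|\beta|<1$, let $\Lambda_\beta$ be the linear map which multiplies $\beta$ by $(1-|\beta|^2)^{-1/2}$ and is the identity on $\beta^\perp$. Each bound state $q$ generates a \emph{solitary wave}
\[
r(t,x)=q(\Lambda_\beta(x-\beta t)).
\]
Since translates of bound states are bound states, its position is arbitrary. We say that a solution $u$ is a \emph{pure multi-soliton at $+\infty$} if there are solitary waves $r_1,\dots,r_N$, $N\ge1$, with distinct velocities, and $\delta>0$, such that
\begin{equation}\label{pure}
\Big\|U(t)-\sum_{n=1}^N(r_n,\partial_tr_n)(t)\Big\|_{H^1\times L^2}=O(e^{-\delta|t|})\quad\text{as }t\to+\infty.
\end{equation}
The definition at $-\infty$ is the same.

\smallskip

Such solutions exist for all choices of the parameters. This was proved by C\^ote-Mu\~noz \cite{CoMu} for ground states, and by C\^ote-Martel \cite{CoMa} for arbitrary bound states. For ground states and $C^2$ nonlinearities, Friederich \cite{Fr} constructed an $N$-parameter family of them, and classified them under an algebraic rate of convergence. For $d=p=3$, Chen-Jendrej \cite{CJ} obtained a classification with no rate assumption, as well as conditional asymptotic stability.

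These works deal with one direction of time. The behavior of the solutions in the other direction, after the waves have collided, is pointed out as unknown in \cite{CoMa}. For integrable equations the multi-solitons are pure at both ends, and collisions are called \emph{elastic}. It is generally expected that this does not happen for nonintegrable equations. Statements of this kind are also a key step in proofs of soliton resolution, see Duyckaerts-Kenig-Merle \cite{DKM}.

Most results on collisions concern asymptotic regimes, where one soliton is small or the relative speed is small. We refer to Martel-Merle \cite{MM1,MM2} and Mu\~noz \cite{Mu} for inelasticity in generalized KdV equations, and to Perelman \cite{Pe}, Moutinho \cite{Mo} and Pilod-Valet \cite{PV} for descriptions of collisions in other models. The closest results to ours are two non-perturbative theorems of Martel and Merle. In \cite{MM3}, they exclude pure multi-solitons for the quartic gKdV equation in an explicit range of speeds, by comparing decay rates in space. In \cite{MM4,MM5}, they prove inelasticity for the 5D energy critical wave equation, for collinear velocities and under a non-cancellation condition on the parameters. There the solitons decay algebraically, and the radiation is detected by channels of energy. This tool is not available for \eqref{NLKG}, where the energy outside a light cone always tends to zero. To our knowledge, inelasticity was not known for \eqref{NLKG} in dimension $d\ge2$ in any regime.

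\smallskip

Our first result settles the case of two incoming ground states. There is no assumption on their signs, positions or distinct velocities, nor on the number and the nature of the outgoing waves.

\begin{thm}\label{th:1}
Let $u$ be a global solution of \eqref{NLKG} which is a pure multi-soliton at $-\infty$, made of two ground states. Then $u$ is not a pure multi-soliton at $+\infty$.
\end{thm}

The second result allows any number of arbitrary bound states at both ends.

\begin{thm}\label{th:2}
Assume $2<p\le3$. Let $u$ be a global solution of \eqref{NLKG} which is a pure multi-soliton at $-\infty$ and at $+\infty$, with respectively $N^-$ and $N^+$ solitary waves. If all the velocities lie in one affine hyperplane of $\R^d$, then $N^-=N^+=1$.
\end{thm}

The geometric assumption holds for collinear velocities. By conservation of energy and momentum (see \eqref{cons}), it also holds whenever $N^-+N^+\le d+1$. For the cubic equation in $\R^{1+3}$, Theorem~\ref{th:2} thus covers all planar collisions, all collisions with two incoming and two outgoing bound states, and all collisions of three bound states which preserve the velocities.

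For this equation, the rate in \eqref{pure} can be removed for ground states. Set $Q_\beta=Q\circ\Lambda_\beta$, and say that $u$ \emph{converges to a sum of $N$ ground states} if
\[
\Big\|U(t)-\sum_{n=1}^N\iota_n(Q_{\beta_n},-\beta_n\cdot\nabla Q_{\beta_n})(\cdot-x_n(t))\Big\|_{H^1\times L^2}\to0,
\]
with signs $\iota_n$, distinct velocities $\beta_n$, and $|x_n(t)-x_{n'}(t)|\to\infty$ for $n\ne n'$. By \cite[Theorem~1.8]{CJ}, when $d=p=3$ such a solution satisfies \eqref{pure} with the same signs and velocities. The following is then immediate.

\begin{cor}\label{cor}
Let $d=p=3$. If a global solution converges to a sum of two ground states as $t\to-\infty$, it does not converge to any sum of ground states as $t\to+\infty$. Nor can a global solution converge at both ends to sums of ground states with all velocities in one plane, if one of the sums has at least two terms.
\end{cor}

In particular, whenever the outcome of the collision of two ground states is a sum of ground states as above plus a free wave, the free wave is not zero.

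\begin{nb}
We give no lower bound on the size of the defect. We do not treat dimension $1$, nor collisions with at least three waves at each end whose velocities are not contained in a hyperplane. Except in Corollary~\ref{cor}, purity means \eqref{pure}, which is the property established in \cite{CoMu,CoMa}.
\end{nb}

The proofs do not describe the collision. If $u$ is pure at both ends, the remainder $v$ obtained by removing the solitary waves decays exponentially in all directions of space-time. The Laplace transform of $(\partial_t^2-\Delta+1)v$ is then holomorphic in a tube, and vanishes on the complex mass shell. On the other hand, each wave scatters the exponential tails of the others, and this creates a singularity at a real point of the mass shell. To obtain a contradiction, we need two points:
\begin{enumerate}
\item the scattering amplitude does not vanish, which is specific to $d\ge2$ (see Section~\ref{s:2});
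\item the Laplace transform can be continued up to the first singularity, across the unstable eigenvalues of the bound states (see Sections~\ref{s:3} and~\ref{s:4}).
\end{enumerate}

Several of the tools are classical. Division by the symbol is the mechanism behind Rellich type theorems, see H\"ormander \cite{H1}. Our division formula comes from the construction of fundamental solutions \cite[\S7.3]{H2}, and its gain at high frequency plays the same role as in Sylvester-Uhlmann \cite{SU}. Point (1) is a non-scattering problem in the sense of \cite{BPS}. The idea of detecting inelasticity in exponential tails appears in \cite{MM3}. The use of analyticity on the mass shell is reminiscent of the theorem of Aks \cite{Aks} in quantum field theory.

\section{Weighted spectral theory for bound states}\label{s:2}

\subsection{Exponential weights}
For a function $g$ on a Euclidean space and $1\le\ell<\infty$, set
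\[
\D_\ell(g)=\{a:\ e^{a\cdot X+\eps|X|}g\in L^\ell\text{ for some }\eps>0\},\qquad \D(g)=\D_2(g).
\]
These sets are open and convex, and they increase as $\ell$ decreases. We write $g\in L^2_a$ if $e^{a\cdot X}g\in L^2$, and we define $H^{\pm1}_a$ likewise. Let
\[
\hat g(\zeta)=\int e^{\zeta\cdot X}g(X)\,dX,\qquad T(O)=\{\zeta:\Re\zeta\in O\}.
\]
Let $O$ be open and convex. By the Paley-Wiener theorem, the transforms of the functions $g$ with $O\subset\D(g)$ are exactly the holomorphic functions on $T(O)$ which are square integrable on $T(K)$ for all compact $K\subset O$. In particular, if $O$ meets $\D(g)$ and $\hat g$ extends to such a function, then $O\subset\D(g)$.

A direction $X_*$ is called \emph{critical} for $g$ at $a$ (in $L^\ell$) if there is no open cone $\Gamma\ni X_*$ and no $\eps>0$ such that $e^{a\cdot X+\eps|X|}g\in L^\ell(\Gamma)$. By compactness, $a\in\D_\ell(g)$ if and only if there is no critical direction. If $(a'-a)\cdot X_*>0$ for some $a'\in\D_\ell(g)$, then $X_*$ is not critical. Hence,
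\begin{equation}\label{normal}
\text{at }a\in\partial\D_\ell(g),\text{ every critical direction is an outer normal to }\D_\ell(g).
\end{equation}

We will use twice the following variant of the Pringsheim-Landau theorem.

\begin{lem}\label{le:P}
Let $a(\lambda)$ be a smooth curve with $a(\lambda)\in\D(g)$ for $\lambda<0$. Assume that $g$ has no critical direction at $a(0)$ other than $X_*$, that $a'(0)\cdot X_*>0$, and that $g$ does not change sign for large $|X|$ in a cone around $X_*$. If $\lambda\mapsto\hat g(a(\lambda))$ extends smoothly across $0$, then $|X|^je^{a(0)\cdot X}g\in L^1$ for all $j\ge0$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a narrow cone around $X_*$. The contribution to $\hat g(a(\lambda))$ of the complement of $\Gamma$, or of a bounded set, is smooth across $0$. For $\lambda$ small and $X\in\Gamma$ large,
\[
\partial_\lambda^je^{a(\lambda)\cdot X}=\big((a'(\lambda)\cdot X)^j+O(|X|^{j-1})\big)e^{a(\lambda)\cdot X}\ge c_j|X|^je^{a(\lambda)\cdot X},\quad c_j>0.
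\]
We conclude by Fatou's lemma as $\lambda\uparrow0$.
\end{proof}

\subsection{Division by the symbol}
In Sections~\ref{s:2} and~\ref{s:3}, the space-time variable is $X=(\tau,y)$, the dual variable is $\zeta=(s,\eta)$, and $(e_j)$ is the canonical basis of $\R^d$. We use the bilinear form $\la\zeta,\zeta'\ra=\eta\cdot\eta'-ss'$. A real vector $a$ is \emph{spacelike} if $\la a,a\ra>0$. The operator $\opP=\partial_\tau^2-\Delta+1$ has symbol
\[
\pp(s,\eta)=1-\la\zeta,\zeta\ra=\mu(s)^2-\eta\cdot\eta,\qquad\mu(s)=\sqrt{1+s^2}.
\]
We use $\mu(s)$ only when $\Re s>0$ or $s=0$, with $\Re\mu(s)>0$.

\begin{lem}\label{le:circle}
For all $\rho>0$, there is $c_0>0$ with the following property. To each $(s_0,\eta)\in\C^{1+d}$ one can associate, measurably, an index $j$ and a radius $\varrho\in(0,\rho]$ such that
\[
|\pp(s,\eta+ze_j)|\ge c_0(1+|s_0|+|\eta|)\quad\text{for }|z|=\varrho,\ |s-s_0|\le c_0.
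\]
\end{lem}

\begin{proof}
Choose $j$ with $|\eta_j|$ maximal, and write $\pp(s_0,\eta+ze_j)=-(z-z_1)(z-z_2)$. One of the radii $\rho/3,2\rho/3,\rho$ is at distance at least $\rho/6$ from $|z_1|$ and $|z_2|$. On the corresponding circle,
\[
|\pp(s_0,\eta+ze_j)|\gtrsim(1+|z_1|)(1+|z_2|)\ge1+2|\eta_j|+|\pp(s_0,\eta)|\gtrsim1+|s_0|+|\eta|.
\]
Replacing $s_0$ by $s$ changes $\pp$ by at most $c_0(2|s_0|+c_0)$.
\end{proof}

For $G$ holomorphic on the complex ball of center $\eta$ and radius $2\rho$, the mean value inequality gives
\begin{equation}\label{cauchy}
\bigg|\frac1{2i\pi}\oint_{|z|=\varrho}\frac{G(\eta+ze_j)}{\pp(s,\eta+ze_j)}\frac{dz}z\bigg|\le\frac{C\|G\|_{L^2(|\eta'-\eta|<2\rho)}}{1+|s_0|+|\eta|}.
\end{equation}
If $G/\pp(s,\cdot)$ is holomorphic, the integral is its value at $\eta$. Thus, a holomorphic quotient $G/\pp$ is square integrable above compact sets as soon as $G$ is. Moreover, the zeros of $\pp$ are simple, as are those of $\pp(s,\cdot)$ when $\mu(s)\neq0$. So the quotient is holomorphic if and only if $G$ vanishes on the zero set. This last property propagates.

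\begin{lem}\label{le:prop}
Let $O$ be a connected open set, and assume one of the following.
\begin{itemize}
\item[(i)] $O\subset\R^{1+d}$ consists of spacelike vectors, and $Z=\{\pp=0\}$.
\item[(ii)] $s$ is fixed, $O\subset\{a\in\R^d:|a|>\Re\mu(s)\}$, and $Z=\{\pp(s,\cdot)=0\}$.
\end{itemize}
If $G$ is holomorphic on $T(O)$ and vanishes on $Z\cap T(O_1)$ for some nonempty open set $O_1\subset O$, then $G$ vanishes on $Z\cap T(O)$.
\end{lem}

\begin{proof}
Since $Z$ is a complex manifold, it suffices to show, for a dense set of points $a+ib\in Z\cap T(O)$, that every path $a(\lambda)$ in $O$ starting from $a$ lifts to a path $a(\lambda)+ib(\lambda)$ in $Z$ starting from $a+ib$.

(i) The equations of $Z$ are $\la a,b\ra=0$ and $\la b,b\ra=\la a,a\ra-1$. We may assume $b\ne0$. As $d\ge2$, the Lorentz orthogonal of $a$ is spanned by null vectors, so it contains a null vector $n$ with $\la n,b\ra\ne0$. Choose a path of Lorentz transformations $M_\lambda$, starting from the identity, such that $M_\lambda a$ is proportional to $a(\lambda)$. Set $b(\lambda)=M_\lambda(b+z(\lambda)n)$, where $2z(\lambda)\la n,b\ra=\la a(\lambda),a(\lambda)\ra-\la a,a\ra$.

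(ii) Write $\mu(s)=m+im'$. The equations of $Z$ are
\begin{equation}\label{zeros}
b=\frac{mm'}{|a|^2}a+b^\perp,\quad a\cdot b^\perp=0,\quad|b^\perp|^2=(|a|^2-m^2)\Big(1+\frac{m'^2}{|a|^2}\Big).
\end{equation}
We rotate and rescale $b^\perp$ along the path.
\end{proof}

\subsection{Analysis of $\opL$}
Let $V$ be a real function on $\R^d$ with $|V(y)|\le Ce^{-\delta|y|}$, $\delta>0$, and let
\[
\opL=-\Delta+1-V.
\]
Note that $\D(V\varphi)\supset\D(\varphi)+B(0,\delta)\supset\overline{\D(\varphi)}$.

\begin{lem}\label{le:S}
Let $\Re s>0$ or $s=0$, let $m=\Re\mu(s)$, and assume $(\opL+s^2)\varphi=F$.

{\rm(i)} If $\varphi\in L^2_b$ for some $b\in\D(F)\cap B(0,m)$, then $\D(F)\cap B(0,m)\subset\D(\varphi)$.

{\rm(ii)} Let $s$ be real, and let $\mathcal C\subset\D(F)$ be a connected open subset of the real sphere of radius $m$. If the transform of $V\varphi+F$ vanishes on $\mathcal C$ near some point $\eta_*\in\mathcal C\cap\overline{\D(\varphi)}$, then $\mathcal C\subset\D(\varphi)$.

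{\rm(iii)} If $F=0$ and $\D(\varphi)\not\subset B(0,m)$, then $\varphi=0$.
\end{lem}

\begin{proof}
Let $G$ be the transform of $V\varphi+F$, so that $\pp(s,\cdot)\hat\varphi=G$.

(i) By \eqref{zeros}, $\pp(s,\cdot)$ has no zero above $B(0,m)$. Dividing $G$ by $\pp$ near $b$, we obtain $b\in\D(\varphi)$. In the same way, $\D(\varphi)$ is relatively closed in the convex set $\D(F)\cap B(0,m)$.

(ii) The function $G$ is holomorphic above a small ball centered at $\eta_*$. It vanishes on the real sphere near $\eta_*$, hence on its complexification $\{\pp(s,\cdot)=0\}$ near $\eta_*$. By \eqref{zeros}, this accounts for all the zeros above a small enough ball. Thus $\eta_*\in\D(\varphi)$. Since $G=0$ on $\mathcal C\cap\D(\varphi)$, by analyticity the argument applies at any limit point of this set in $\mathcal C$.

(iii) By Lemma~\ref{le:prop}~(ii), applied to small balls, $\D(\varphi)$ is relatively closed in the connected set $\{|a|>m\}$. So it contains this set, and $\D(\varphi)=\R^d$ by convexity. Now, \eqref{cauchy} gives, uniformly in $b$,
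\[
|b|\,\|\varphi\|_{L^2_b}\le C\|\widehat{V\varphi}\|_{L^2(T(B(b,\delta)))}\le C\|\varphi\|_{L^2_b},
\]
and we take $|b|$ large.
\end{proof}

We record two consequences. First, let $c>0$ and $|b|<\mu(c)$. For $s$ close to $c$, the operator $\opL+s^2:H^1_b\to H^{-1}_b$ is a compact perturbation of an isomorphism. By (i), its kernel consists of $L^2$ eigenfunctions of $\opL$. The negative spectrum of $\opL$ is finite, so the inverse
\begin{equation}\label{res}
\opR(s)=(\opL+s^2)^{-1}:H^{-1}_b\to H^1_b
\end{equation}
is meromorphic near $c$, with no pole except possibly $c$.

Second, let $q$ be a bound state. From $q=(1-\Delta)^{-1}f(q)$, \eqref{decay} and the asymptotics of the kernel of $(1-\Delta)^{-1}$,
\begin{equation}\label{far}
q(y)=|y|^{-\frac{d-1}2}e^{-|y|}\big(C_d\widehat{f(q)}(y/|y|)+o(1)\big)\quad\text{as }|y|\to\infty,\quad C_d>0.
\end{equation}
By (ii) and (iii), with $s=0$ and the potential $|q|^{p-1}$,
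\begin{equation}\label{farnz}
\widehat{f(q)}\text{ does not vanish identically on any open subset of }\mathbb S^{d-1}.
\end{equation}

\subsection{A non-vanishing property}\label{s:nv}
Let $V=f'(q)$, where $q$ is a bound state, so that $0\le V\le Ce^{-(p-1)|y|}$. Let $c>0$ and $\gamma=\mu(c)$. We consider distinct unit vectors $\theta_1,\dots,\theta_K$, $K\ge1$, and $\eta_*\in\R^d$ such that
\begin{equation}\label{cap}
|\eta_*|=\gamma,\qquad|\eta_*-\gamma\theta_n|<p-1\quad\text{for }n=1,\dots,K.
\end{equation}

\begin{prop}\label{pr:nv}
Let $J=\sum_n\Pi_n(y)e^{-\gamma\theta_n\cdot y}$, where $\Pi_n$ is a polynomial in the projection of $y$ on $\theta_n^\perp$. Let $b\in B(0,\gamma)\cap\bigcap_nB(\gamma\theta_n,p-1)$ and $\varphi\in H^1_b$ satisfy $(\opL+c^2)\varphi=VJ$. Assume that the transform of $V(J+\varphi)$ vanishes on $\gamma\mathbb S^{d-1}$ near $\eta_*$, and that one of the following holds.
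\begin{itemize}
\item[(A)] $q=\pm Q$, $K=1$, $\theta_1=e_1$, and $\Pi_1$ is a constant multiple of $y_2$.
\item[(B)] $p\le3$.
\end{itemize}
Then $J=0$ and $\varphi=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{le:S}~(i), $\D(\varphi)\supset\D(VJ)\cap B(0,\gamma)$, so $\eta_*\in\overline{\D(\varphi)}$. If $J=0$, then $\varphi=0$ by Lemma~\ref{le:S}~(ii)--(iii). Assume $J\ne0$. Taking real or imaginary parts and discarding some indices, we may assume that $\varphi$ is real and that all the $\Pi_n$ are real and nonzero. Consider the spherical caps
\[
\mathcal C_n=\gamma\mathbb S^{d-1}\cap B(\gamma\theta_n,p-1),
\]
and let $\mathcal C$ be the component of $\bigcap_n\mathcal C_n$ containing $\eta_*$. By Lemma~\ref{le:S}~(ii), $\mathcal C\subset\D(\varphi)$.

\smallskip

\emph{Case} (A). We may take $J=y_2e^{-\gamma y_1}$. Since $\gamma e_1\in\D(\varphi)$, we can test the equation $(\gamma^2-\Delta)\varphi=V(J+\varphi)$ against $y_2e^{\gamma y_1}$. This gives
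\begin{equation}\label{pos}
\int Vy_2^2+\int Ve^{\gamma y_1}y_2\varphi_{\rm o}=0,
\end{equation}
where $\varphi_{\rm o}$ is the part of $\varphi$ which is odd in $y_2$. We claim that $y_2\varphi_{\rm o}\ge0$, which contradicts \eqref{pos}.

We may replace $b$ by $(1-\eps)\gamma e_1$, with $\eps>0$ small. On odd functions we have $\opL\ge0$, so $\opL+c^2$ is an isomorphism between the odd parts of $H^1_b$ and $H^{-1}_b$. Hence $\varphi_{\rm o}$ is the limit, as $R\to\infty$, of the odd solutions $\varphi_R\in H^1_b$ of $(\opL+c^2)\varphi_R=\mathbf 1_{|y|<R}VJ$. By Lemma~\ref{le:S}~(i), $\varphi_R\in H^1$. The function $\psi=\mathbf 1_{y_2\varphi_R<0}\,\varphi_R\in H^1$ is odd, and
\[
c^2\|\psi\|_{L^2}^2\le((\opL+c^2)\psi,\psi)=\int_{|y|<R}VJ\psi\le0.
\]
So $\psi=0$, and the claim follows.

\smallskip

\emph{Case} (B). Here $p-1<2\gamma$, so the caps $\mathcal C_n$ are not dense in the sphere. They are distinct, have the same radius and share a point. Therefore some point $\eta_1\in\partial\mathcal C$ lies on the boundary of only one of them, say $\mathcal C_1$. Indeed, this is clear for arcs when $d=2$; when $d\ge3$, the pairwise intersections of the boundaries have codimension at least two and do not disconnect the sphere.

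Let $\nu=(\eta_1-\gamma\theta_1)/(p-1)$. This is a unit vector with nonzero projection on $\theta_1^\perp$. Moving $\eta_1$ along $\partial\mathcal C_1$ if $d\ge3$, we may assume that the top degree part of $\Pi_1$ does not vanish at $\nu$. Then $|\Pi_1|$ is bounded from below for large $|y|$ in a cone around $\nu$.

Set $g=V\Pi_1e^{-\gamma\theta_1\cdot y}$. Since $\D(g)\supset B(\gamma\theta_1,p-1)$, its only possible critical direction at $\eta_1$ is $\nu$. On $\mathcal C$, $\hat g$ coincides with the transform of $g-VJ-V\varphi$, which is holomorphic near $\eta_1$. We apply Lemma~\ref{le:P} along the meridian from $\gamma\theta_1$ to $\eta_1$, and obtain
\[
\int|y|^j\,|e^{\nu\cdot y}q(y)|^{p-1}dy<\infty\quad\text{for all }j.
\]
As $e^{\nu\cdot y}q$ is bounded and $p-1\le2$, we have $|y|^je^{\nu\cdot y}q\in L^2$ for all $j$. So $\hat q$ is smooth on $\nu+i\R^d$, where $\widehat{f(q)}=(1-\eta\cdot\eta)\hat q$. Thus the Taylor series at $\nu$ of the holomorphic function $\widehat{f(q)}$ is formally divisible by $1-\eta\cdot\eta$. Hence $\widehat{f(q)}$ vanishes on $\mathbb S^{d-1}$ near $\nu$, which contradicts \eqref{farnz}.
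\end{proof}

\section{The linearized flow around a bound state}\label{s:3}

Let
\[
2^*=\frac{2(d+1)}{d-1},\qquad2_*=\frac{2(d+1)}{d+3}.
\]
We have $L^{2_*}\subset H^{-1}$, both on $\R^{1+d}$ and on $\R^d$. The partial Laplace transform is denoted by $\tilde v(s,y)=\int e^{s\tau}v(\tau,y)\,d\tau$.

\subsection{Continuation of the Laplace transform}

\begin{prop}\label{pr:cont}
Let $V(y)$ be real, with $|V|\le Ce^{-\delta|y|}$. Let $a_*=(s_*,\eta_*)$ be spacelike, with $s_*>0$. Assume
\[
(\opP-V)v=g,\qquad a_*\in\D_{2_*}(g),\qquad\lambda a_*\in\D(v)\ \text{ for }0<\lambda<1.
\]
If $\la a_*,a_*\ra<1$ and $-s_*^2$ is an eigenvalue of $\opL$, assume moreover that
\begin{equation}\label{E}
s\mapsto\int\tilde v(s)Y\,dy\text{ extends holomorphically near }s_*,\text{ for all }Y\in\ker(\opL+s_*^2).
\end{equation}
Then $a_*\in\D(v)$.
\end{prop}

The integral in \eqref{E} is defined for $0<\Re s<s_*$, since $B(0,\mu(s_*))\subset\D(Y)$ by Lemma~\ref{le:S}~(i).

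\begin{proof}
\emph{Step 1. A Fredholm equation.} Let $\rho>0$ be small, $B=B(\eta_*,3\rho)$ and $O^-=(s_*-\rho,s_*)\times B$. By the decay of $V$, we have $O^-\subset\D(Vv)$. So $G=\hat g+\widehat{Vv}$ is holomorphic on $T(O^-)$. It equals $\pp\hat v$ above a neighborhood of $\lambda a_*$, for $\lambda<1$ close to $1$. By Lemma~\ref{le:prop}~(i), $G/\pp$ is holomorphic on $T(O^-)$.

Let $\mathcal H$ be the Hilbert space of holomorphic functions $F$ on $T(B)$ defined by any of the equivalent norms
\[
\|F\|_s^2=\int_{T(B)}\frac{|F(\eta)|^2}{(1+|s|+|\eta|)^2}.
\]
The map $s\mapsto G(s)=G(s,\cdot)\in\mathcal H$ is holomorphic for $s_*-\rho<\Re s<s_*$. Since $L^{2_*}\subset H^{-1}(\R^{1+d})$, the map $s\mapsto\hat g(s)\in\mathcal H$ is holomorphic on the strip $|\Re s-s_*|<\rho$, and $\|\hat g(s)\|_s$ is square integrable there.

Fix $s_0$ with $\Re s_0=s_*$. For $|s-s_0|<c_0$ and $F\in\mathcal H$, let $E(s)F\in L^2_{\eta_*}$ be the function whose transform on $\eta_*+i\R^d$ is the contour integral in \eqref{cauchy}, applied to $F$. Set $K(s)F=\widehat{VE(s)F}$. These operators are holomorphic in $s$ and, uniformly in $s_0$,
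\begin{equation}\label{K}
\|E(s)F\|_{L^2_{\eta_*}}\le C\|F\|_{s_0},\qquad\|K(s)F\|_{s_0}\le\frac C{1+|s_0|}\|F\|_{s_0}.
\end{equation}
Moreover, $K(s)$ is compact on $\mathcal H$. Indeed, it is bounded into the holomorphic functions of $L^2(T(B(\eta_*,4\rho)))$, and the weight defining $\mathcal H$ tends to zero at infinity. Decreasing $c_0$ if needed, for $|s-s_0|<c_0$ and $\Re s<s_*$ we have $E(s)G(s)=\tilde v(s)$, and thus
\begin{equation}\label{fred}
(1-K(s))G(s)=\hat g(s).
\end{equation}

\emph{Step 2. $G$ extends holomorphically near $s_0$.} We supplement \eqref{fred} with linear forms $l(s)$ on $\mathcal H$, holomorphic near $s_0$, such that $l(s)G(s)$ extends holomorphically near $s_0$. For each zero $\eta^0\in T(B)$ of $\pp(s_0,\cdot)$, we take
\[
l(s)F=F\big(\mu(s)\eta^0/\mu(s_0)\big),\quad\text{so that }l(s)G(s)=0.
\]
If $s_0=s_*$ and $\la a_*,a_*\ra<1$, we also take $l(s)F=\int(E(s)F)Y$ for $Y\in\ker(\opL+s_*^2)$. This is allowed by \eqref{E}.

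Let $F\in\ker(1-K(s_0))$ be annihilated by all the forms $l(s_0)$. Then $F/\pp(s_0,\cdot)$ is holomorphic on $T(B)$, so $\varphi=E(s_0)F$ satisfies $B\subset\D(\varphi)$ and $(\opL+s_0^2)\varphi=0$. Suppose $\varphi\ne0$. By Lemma~\ref{le:S}~(iii) and (i), we have $|\eta_*|<\Re\mu(s_0)$ and $\varphi\in L^2$. As $\opL$ is self-adjoint, $s_0=s_*$, and so $\la a_*,a_*\ra<1$. But then $\varphi$ is orthogonal to $\ker(\opL+s_*^2)$, which is absurd. Hence $\varphi=0$ and $F=0$.

Since $\ker(1-K(s_0))$ has finite dimension, we can select finitely many forms such that $M(s)=(1-K(s),l_1(s),\dots,l_k(s))$ is injective with closed range at $s_0$. If $M'$ is a bounded left inverse of $M(s_0)$, then $(M'M(s))^{-1}M'$ is a holomorphic left inverse of $M(s)$ near $s_0$. As $M(s)G(s)$ extends, so does $G(s)$.

\smallskip

\emph{Step 3. Conclusion.} For $|s_0|$ large, by \eqref{K} and \eqref{fred}, $G$ extends to the whole disc $|s-s_0|<c_0$, with $\|G(s)\|_s\le C\|\hat g(s)\|_s$. Together with Step~2 and compactness, this extends $G$ to $T(O)$, where $O=(s_*-\eps,s_*+\eps)\times B$, and $(1+|\zeta|)^{-1}G\in L^2(T(O))$. By Lemma~\ref{le:prop}~(i) and \eqref{cauchy}, $G/\pp$ is holomorphic on $T(O)$ and square integrable above compact sets. It extends $\hat v$, so $O\subset\D(v)$.
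\end{proof}

\subsection{Scattering of a tail}
We return to the setting of \S\ref{s:nv}, and assume \eqref{cap}. Let $r_n$ be a solitary wave with velocity $-(c/\gamma)\theta_n$ and profile $q_n$, for $n=1,\dots,K$. Set
\[
\Omega=y_1\partial_{y_2}-y_2\partial_{y_1}.
\]

\begin{prop}\label{pr:tail}
Assume one of the following.
\begin{itemize}
\item[(A)] $q=\pm Q$, $K=1$, $\theta_1=e_1$, $q_1$ is a ground state, and $\opZ=\Omega$.
\item[(B)] $p\le3$ and $\opZ$ is the identity.
\end{itemize}
Let $a_*=(c,\eta_*)$. Then there are no functions $v$, $g$ such that
\[
(\opP-V)v=\mathbf 1_{\tau>0}V\sum_{n=1}^K\opZ r_n+g,\qquad a_*\in\D_{2_*}(g),
\]
and such that $\D(v)$ contains all the points $(s,\eta)$ close to $a_*$ with $s<c$.
\end{prop}

\begin{proof}
\emph{Step 1. Plane waves.} Write $\la k\ra=(1+|k|^2)^{1/2}$, and let $\kappa_0>0$ be small. In coordinates $x=z\theta_n+x'$, $x'\in\theta_n^\perp$, we decompose $q_n=q_n^\flat+q_n^\sharp$, where
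\begin{gather*}
q_n^\flat(x)=\int_{k\in\theta_n^\perp,\,|k|<\kappa_0}A_n(k)e^{-\la k\ra z+ik\cdot x'}dk,\\
A_n(k)=\frac{\widehat{f(q_n)}(\la k\ra\theta_n-ik)}{2(2\pi)^{d-1}\la k\ra}.
\end{gather*}
The function $A_n$ is analytic near $0$, and not identically zero by \eqref{farnz}. If $q_n$ is a ground state, then $A_n(0)\ne0$.

After Fourier transform in $x'$, $q_n$ is the convolution in $z$ of $f(q_n)$ with the kernel $e^{-\la k\ra|z|}/(2\la k\ra)$. The kernel for $q_n^\flat$ is $\mathbf 1_{|k|<\kappa_0}e^{-\la k\ra z}/(2\la k\ra)$. Their difference is bounded by $e^{-\la\kappa_0\ra z}$ for all $z\in\R$. Thus, if $\la\kappa_0\ra<p$,
\[
\|q_n^\sharp(z,\cdot)\|_{L^2}+\|\nabla q_n^\sharp(z,\cdot)\|_{L^2}\le Ce^{-\la\kappa_0\ra z}\quad\text{for all }z\in\R.
\]
The wave $r_n$ is obtained by setting $z=c\tau+\gamma\theta_n\cdot y$ and letting $x'$ be the projection of $y$. By \eqref{cap}, for $\kappa_0$ small there is $\eps>0$ such that
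\[
a_*\cdot X-(p-1)|y|-\la\kappa_0\ra(c\tau+\gamma\theta_n\cdot y)\le-\eps|X|\quad\text{for }\tau\ge0.
\]
So the contribution of $q_n^\sharp$ can be included in $g$. The partial Laplace transform of the remaining source term is $VI(s)$, where
\begin{gather*}
I(s)=\int_0^{\kappa_0}\frac{J_\kappa}{c\la\kappa\ra-s}\,\kappa^{d-2}d\kappa,\\
J_\kappa(y)=\opZ\sum_ne^{-\gamma\la\kappa\ra\theta_n\cdot y}\int_{\mathbb S^{d-1}\cap\theta_n^\perp}A_n(\kappa\theta)e^{i\kappa\theta\cdot y}d\theta.
\end{gather*}
Fix $\alpha$ with $\max_n|\eta_*-\gamma\theta_n|<\alpha<p-1$, and let $\mathcal X=e^{-\eta_*\cdot y+\alpha|y|}L^\infty$. For $\kappa_0$ small, $\kappa\mapsto J_\kappa\in\mathcal X$ is analytic near $[-\kappa_0,\kappa_0]$. The function $I$ is holomorphic on $\C\setminus[c,\infty)$. By the Plemelj formula, its jump at $s=c\la\kappa\ra$, $0<\kappa<\kappa_0$, is a nonzero multiple of $J_\kappa$.

\smallskip

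\emph{Step 2. The jump on the mass shell.} Let $b=(1-\eps)\eta_*$, with $\eps>0$ small, and let $\opR(s)$ be as in \eqref{res}. For $s$ in a small disc centered at $c$, with $\Re s<c$, we have $(\Re s,b)\in\D(v)$. Hence
\[
\tilde v(s)=\opR(s)\big(VI(s)+\tilde g(s)\big).
\]
Let $\omega\in\mathbb S^{d-1}$ be close to $\eta_*/\gamma$. The transform of $\opP v$ vanishes at $(s,\mu(s)\omega)$, that is,
\begin{multline*}
\int e^{\mu(s)\omega\cdot y}V\big(I(s)+\opR(s)VI(s)\big)dy\\
=-\hat g(s,\mu(s)\omega)-\int e^{\mu(s)\omega\cdot y}V\opR(s)\tilde g(s)\,dy.
\end{multline*}
The left-hand side is holomorphic on the disc slit along $[c,\infty)$, and the right-hand side on the disc punctured at $c$. So the left-hand side has no jump. Setting $\varphi_\kappa=\opR(c\la\kappa\ra)VJ_\kappa$, we obtain for all small $\kappa>0$
\begin{equation}\label{jump}
\int e^{\mu(c\la\kappa\ra)\omega\cdot y}V(J_\kappa+\varphi_\kappa)\,dy=0.
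\end{equation}

\emph{Step 3. The limit $\kappa\to0$.} In case (A), $J_0$ is a nonzero multiple of $y_2e^{-\gamma y_1}$. In case (B), since $A_n\not\equiv0$ and the $\theta_n$ are distinct, $J_\kappa$ has a first nonzero Taylor coefficient, which is of the form considered in Proposition~\ref{pr:nv}. In both cases, the pair $(J_\kappa,\varphi_\kappa)\in\mathcal X\times H^1_b$ is meromorphic near $\kappa=0$ and not identically zero. Let $(J,\varphi)\neq(0,0)$ be its leading Laurent coefficient. Then $J$ is either zero or the first nonzero Taylor coefficient of $J_\kappa$, and $(\opL+c^2)\varphi=VJ$. By \eqref{jump}, the transform of $V(J+\varphi)$ vanishes on $\gamma\mathbb S^{d-1}$ near $\eta_*$. This contradicts Proposition~\ref{pr:nv}.
\end{proof}

\section{Proof of Theorems~\ref{th:1} and~\ref{th:2}}\label{s:4}

\subsection{Notation}
Let $u$ be a global solution which is a pure multi-soliton at both ends. We index its solitary waves at $\pm\infty$ by two disjoint sets $I^\pm$. The wave $r_n$ has profile $q_n$ and velocity $\beta_n$. With $X=(t,x)$, we set
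\[
\bu_n=\frac{(1,\beta_n)}{\sqrt{1-|\beta_n|^2}},\qquad\rho_n(X)=|\Lambda_{\beta_n}(x-\beta_nt)|,\qquad V_n=f'(r_n).
\]
The energy-momentum vector of $r_n$ is $\mathcal W(q_n)\bu_n$, so that
\begin{equation}\label{cons}
\sum_{n\in I^+}\mathcal W(q_n)\bu_n=\sum_{n\in I^-}\mathcal W(q_n)\bu_n.
\end{equation}
A \emph{frame} is a system of coordinates obtained from $(t,x)$ by a translation and an orthochronous Lorentz transformation. Weights $a$ transform as covectors. The number $s_n(a)=a\cdot\bu_n$ is the time component of $a$ in a rest frame of $r_n$. Let $\opL_n=-\Delta+1-f'(q_n)$.

Fix a smooth function $\chi(t)$ with values in $[0,1]$, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. In a given frame, let $\chi_n=\chi$ for $n\in I^+$, $\chi_n=1-\chi$ for $n\in I^-$, and
\[
R=\sum_n\chi_nr_n,\qquad h=u-R,\qquad H=|h|^{p-1}+|h|^{\min(1,p-1)}.
\]
Since the velocities at each end are distinct, there is $\delta>0$ such that the function $g_0=f(R)-\opP R$ satisfies $|g_0|+|\nabla_Xg_0|\le Ce^{-\delta|X|}$, and
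\begin{equation}\label{pot}
\Big|f'(R+\lambda h)-\sum_n\chi_nV_n\Big|\le C\big(H+e^{-\delta|X|}\big)\quad\text{for }0\le\lambda\le1.
\end{equation}
Finally, we introduce the open convex set
\[
\mathcal U=\{a:\ a\cdot X<\rho_n(X)\text{ for all }n\text{ and all }X\ne0\text{ with }t\le0\}.
\]
If $a\in\mathcal U$, then $e^{a\cdot X-\rho_n}$ decays exponentially on $\{t\le1\}$, $s_n(a)>0$ for all $n$, and $\lambda a\in\mathcal U$ for $0<\lambda\le1$. From $\xi\cdot x\le|\Lambda_{\beta_n}^{-1}\xi|\rho_n+(\xi\cdot\beta_n)t$, we see that
\begin{equation}\label{inU}
(0,\xi)\in\mathcal U\quad\text{if }|\xi|\le1\text{ and }\xi\cdot\beta_n>0\text{ for all }n.
\end{equation}

\subsection{Preliminary estimates}
We use the inequality of Kenig, Ruiz and Sogge \cite[Theorem~2.1]{KRS}: on $\R^{1+d}$, $d\ge2$, one has $\|w\|_{L^{2^*}}\le C\|\opP'w\|_{L^{2_*}}$ for $w\in W^{2,2_*}$, uniformly over the operators $\opP'$ with principal part $\partial_t^2-\Delta$ and constant complex lower order coefficients. By conjugation and mollification,
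\begin{equation}\label{KRS}
\|e^{a\cdot X}v\|_{L^{2^*}}\le C\|e^{a\cdot X}\opP v\|_{L^{2_*}}\quad\text{for all }a\in\D(v).
\end{equation}
Note that multiplication by a function of $L^{(d+1)/2}$ maps $L^{2^*}$ to $L^{2_*}$.

\begin{lem}\label{le:A}
In every frame, there is $\delta>0$ such that
\[
e^{\delta|X|}(|h|+|\nabla_Xh|)\in L^{2^*}(\R^{1+d}),\qquad e^{\delta|X|}H\in L^{\frac{d+1}2}(\R^{1+d}).
\]
The same $\delta$ can be used for a compact set of frames.
\end{lem}

\begin{proof}
Outside a bounded set, the cutoffs associated to two frames differ only in a spacelike cone, on which $\rho_n\gtrsim|X|$. So a change of frame modifies $h$ and $\nabla_Xh$ by $O(e^{-\delta|X|})$, and it is enough to work in the original frame. The constant $\delta$ may decrease from line to line.

For $T$ large, $U(T)$ is $O(e^{-\delta T})$ in the energy norm of $\{|x|>T\}$. After truncation, these data generate a global solution, which stays $O(e^{-\delta T})$ by conservation of energy. By finite speed of propagation, it coincides with $u$ for $|t|\le T$, $|x|>4T$. Together with \eqref{pure}, this shows that the $H^1$ norm of $h$ on the unit cube centered at $X$ is $O(e^{-\delta|X|})$.

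Since $U$ is bounded in the energy space, the Strichartz estimates of the Cauchy theory \cite{GV} bound $u$ in $L^\ell([T,T+1]\times\R^d)$, uniformly in $T$. Here $\ell=2(d+1)/(d-2)$ if $d\ge3$, and $\ell$ is any large exponent if $d=2$. As $(p-1)(d+1)/2<\ell$, the estimate on $H$ follows by interpolation on unit cubes.

Let $\partial^\eps$ be a difference quotient of step $\eps\le1$ in a coordinate direction, and let $H^\eps$ be the sum of $H$ and of its corresponding translate. From $\opP h=f(R+h)-f(R)+g_0$, we get
\[
|\opP\partial^\eps h|\le C\big((1+H^\eps)|\partial^\eps h|+H^\eps+e^{-\delta|X|}\big).
\]
Uniformly in $\eps$, $H^\eps$ is the sum of a bounded function and of a function with arbitrarily small $L^{(d+1)/2}$ norm. Thus, for $|a|$ small, \eqref{KRS} gives
\[
\|e^{a\cdot X}\partial^\eps h\|_{L^{2^*}}\le\tfrac12\|e^{a\cdot X}\partial^\eps h\|_{L^{2^*}}+C\|e^{a\cdot X}\partial^\eps h\|_{L^{2_*}}+C.
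\]
The left-hand side is finite because $H^1(\R^{1+d})\subset L^{2^*}$. The $L^{2_*}$ norm is bounded uniformly in $\eps$, by the $H^1$ estimate on cubes. We conclude by letting $\eps\to0$.
\end{proof}

\subsection{The set of admissible weights}
In both proofs, we consider a function $v$ such that
\begin{equation}\label{lin}
\opP v=Wv+g,\quad0\in D:=\D_{2^*}(v),\quad e^{\delta|X|}\Big(W-\sum_n\chi_nV_n\Big)\in L^{\frac{d+1}2}.
\end{equation}
We call \emph{spectral} the finitely many hyperplanes $\{s_j=\nu\}$, where $j\in I^+$, $\nu>0$, and $-\nu^2$ is an eigenvalue of $\opL_j$.

\begin{lem}\label{le:D}
{\rm(i)} Let $a\in\overline D\cap\mathcal U$, and assume that $v$ has no critical direction at $a$ (in $L^{2^*}$) other than $X_*$. If $X_*$ is the direction of $\bu_j$ for some $j\in I^+$, then $a\in\D_{2_*}((W-V_j)v)$. Otherwise, $a\in\D_{2_*}(Wv)$.

{\rm(ii)} Let $O\subset\mathcal U\cap\D_{2_*}(g)$ be an open set of spacelike weights. If $D$ has a unique supporting hyperplane at $a\in O\cap\partial D$, then it is a spectral hyperplane $\{s_j=\nu\}$, we have $\la a,a\ra<1$, and \eqref{E} fails in a rest frame of $r_j$.

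{\rm(iii)} Every point of $O\cap\partial D$ lies on a spectral hyperplane, and on at least two of them if $\la a,a\ra=1$.
\end{lem}

\begin{proof}
(i) By \eqref{lin} and H\"older's inequality, $a\in\D_{2_*}((W-\sum\chi_nV_n)v)$. The potential $V_n$ decays exponentially away from the directions $\pm\bu_n$, so only these can be critical for $V_nv$. The direction $-\bu_n$ is not critical for $v$, since $0\in D$ and $s_n(a)>0$. Near the direction $\bu_n$, we have $\chi_n=0$ if $n\in I^-$ and $\chi_n=1$ if $n\in I^+$. The result follows.

(ii) By \eqref{normal} and (i), $a\in\D_{2_*}((\opP-V)v)$. Here $V=V_j$ if the outer normal is $\bu_j$ with $j\in I^+$, and $V=0$ otherwise. We work in a rest frame of $r_j$ in the first case, and of any $r_n$ in the second. If the conclusion were false, Proposition~\ref{pr:cont} would give $a\in\D(v)$. Then $a\in\D_{2_*}(\opP v)$, and $a\in D$ by \eqref{KRS}, which is absurd.

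(iii) The points with a unique supporting hyperplane are dense in the boundary of an open convex set. This gives the first statement. If $a$ lies on only one spectral hyperplane, then $\partial D$ coincides with it near $a$, and (ii) gives $\la a,a\ra<1$.
\end{proof}

\subsection{Two ground states. Proof of Theorem~\ref{th:1}}
We argue by contradiction. After reversing time, $I^+=\{1,2\}$ and $q_1$, $q_2$ are ground states.

\smallskip

\emph{Step 1. Choice of the frame.} Let $M=\mathcal W(Q)$. Consider first a frame in which the total momentum vanishes and $\beta_1=-\beta_2=\beta_0e_1$, with $\beta_0>0$. The total energy is $2\sqrt{M^2+k_0^2}$, where $k_0=M\beta_0/\sqrt{1-\beta_0^2}$. We claim that $|\beta_n|\le\beta_0$ for all $n\in I^-$. If $I^-$ has one element, then $\beta_n=0$. Otherwise, let $k$ be the norm of the momentum of $r_n$. The other waves of $I^-$ carry the opposite momentum, so their total energy is at least $\sqrt{M^2+k^2}$, and so is the energy of $r_n$. By \eqref{cons}, $k\le k_0$. Since $\mathcal W(q_n)\ge M$, the claim follows.

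Now boost along $e_1$ to bring $r_2$ to rest. The first component of $\beta_n$ becomes $(\beta_{n,1}+\beta_0)/(1+\beta_0\beta_{n,1})$. So in the new frame, each velocity is zero or has a positive first component. Boosting slightly further, we obtain a frame in which $\beta_2=\eps e_1$, with $\eps>0$ small. We work in this frame, with the origin on the trajectory of the center of $r_1$.

Let $(\tau,y)$ be the rest frame of $r_1$ obtained by a boost along $e_1$. There, $r_1=\pm Q(y)$ and $r_2$ has velocity $-(c/\gamma)e_1$, where $c>0$ and $\gamma=\mu(c)$ do not depend on $\eps$. In the frame $(t,x)$, define
\[
a_*=(0,\xi),\qquad\xi=\xi_1e_1+\sqrt{1-\xi_1^2}\,e_d,\qquad\xi_1=\frac{c\sqrt{1-|\beta_1|^2}}{|\beta_1|}\in(0,1).
\]
In the frame $(\tau,y)$, we have $a_*=(c,\eta_*)$ with $|\eta_*|=\gamma$. As $\eps\to0$, $\xi\to e_1$ and $\eta_*\to\gamma e_1$. So for $\eps$ small, \eqref{cap} holds with $K=1$ and $\theta_1=e_1$. Also $\xi\cdot\beta_n>0$ for all $n$, so that $a_*\in\mathcal U$ by \eqref{inU}.

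\smallskip

\emph{Step 2. The equation of $\Omega u$.} The rotation field $\Omega$ of the frame $(\tau,y)$ commutes with $\opP$, and $\Omega r_1=0$. Set
\[
v=\Omega u-\sum_{n\ne1}\chi_n\Omega r_n,\qquad W=f'(u).
\]
By Lemma~\ref{le:A} and \eqref{pot}, \eqref{lin} holds with $\delta$ independent of $\eps$, and
\[
g=\sum_{n\ne1}\big((W-V_n)\chi_n\Omega r_n-[\partial_t^2,\chi_n]\Omega r_n\big),\qquad0\in\D_{2_*}(g).
\]
Write $g=\mathbf 1_{\tau>0}V_1\Omega r_2+g_1$. We claim that $a_*\in\D_{2_*}(g_1)$. In the region $t\le1$, this follows from $a_*\in\mathcal U$. For $t\ge1$, we have
\[
g_1=(W-V_1-V_2+\mathbf 1_{\tau\le0}V_1)\Omega r_2.
\]
In this region the first factor belongs to $e^{-\delta|X|}L^{(d+1)/2}$ (after decreasing $\delta$ independently of $\eps$), while $\xi\cdot x\le\rho_2+\eps t$. This proves the claim for $\eps<\delta$.

Next, $\rho_2\ge|c\tau+\gamma y_1|$, so $\D(\mathbf 1_{\tau>0}V_1\Omega r_2)$ contains $\{s<c,\ |\eta-\gamma e_1|<p-1\}$. Let $O^-$ be the intersection of $\{s_1<c\}$ with a small ball centered at $a_*$. By convexity, the connected open set
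\[
O=\{\lambda a:\ 0<\lambda\le1,\ a\in O^-\}
\]
is contained in $\mathcal U\cap\D_{2_*}(g)$. It consists of spacelike weights, and it meets $D$.

\smallskip

\emph{Step 3. $O\subset D$.} Otherwise, $O$ contains a point $a\in\partial D$ with a unique supporting hyperplane. By Lemma~\ref{le:D}~(ii), $\la a,a\ra<1$ and $s_j(a)=\nu$ for some $j\in\{1,2\}$ for which \eqref{E} fails. Here $-\nu^2$ is the negative eigenvalue of $-\Delta+1-f'(Q)$. Since $s_2(a_*)=O(\eps)$, we have $s_2<\nu$ on $O$ if $\eps$ and the ball are small. So $j=1$ and $\nu<c$.

Let $Y$ be the radial eigenfunction. Then $\int(\Omega u)Y\,dy=0$ for almost all $\tau$, so that
\[
\int\tilde v(s)Y\,dy=-\sum_{n\ne1}\iint e^{s\tau}Y(y)\chi_n\Omega r_n\,dy\,d\tau.
\]
Recall that $e^{m|y|}Y\in L^2$ for all $m<\mu(\nu)$. Let us check that each integral converges uniformly for $s$ near $\nu$. For $n\in I^-$, this holds because $a=(\nu,\eta)\in\mathcal U$ and $|\eta|<\mu(\nu)$. For $n=2$, only the region $\tau>0$ matters. Since $(\nu\gamma/c)^2=\nu^2+\nu^2/c^2<\mu(\nu)^2$, there is $\lambda<1$ with $\lambda c>\nu$ and $\lambda\gamma<\mu(\nu)$, and we use $\rho_2\ge\lambda(c\tau-\gamma|y|)$. Thus \eqref{E} holds, which is a contradiction.

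\smallskip

\emph{Step 4. Conclusion.} Since $O^-\subset D$, the only possible critical direction of $v$ at $a_*$ is $\bu_1$. By Lemma~\ref{le:D}~(i),
\[
(\opP-V_1)v=\mathbf 1_{\tau>0}V_1\Omega r_2+g_2,\qquad g_2=g_1+(W-V_1)v,\qquad a_*\in\D_{2_*}(g_2).
\]
This contradicts Proposition~\ref{pr:tail}~(A), and Theorem~\ref{th:1} is proved.\qed

\subsection{Velocities in a hyperplane. Proof of Theorem~\ref{th:2}}
We argue by contradiction. After reversing time if necessary, $I^+\supset\{1,2\}$. Lorentz transformations act projectively on velocities, so they preserve the assumption. We go to a rest frame of $r_2$, rotate, and boost along $e_1$, to obtain
\[
\beta_{n,d}=0\ \text{ and }\ \beta_{n,1}>0\ \text{ for all }n,\qquad\beta_1,\beta_2\in\R e_1,\qquad|\beta_1|>|\beta_2|.
\]
By Lemma~\ref{le:A} and \eqref{pot}, \eqref{lin} holds with $v=h$, $W=\int_0^1f'(R+\lambda h)\,d\lambda$ and $g=g_0$. Let $p_1=p-1\in(1,2]$.

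\smallskip

\emph{Step 1. The interaction term.} For distinct $j,k\in I^+$, set
\[
\Phi_{jk}=p_1\rho_j+\rho_k,\quad S_{jk}=\{a:\ a\cdot X<\Phi_{jk}(X)\text{ for all }X\ne0\},\quad S=\bigcap_{j\neq k}S_{jk}.
\]
We have $|g_0|\le C\sum_ne^{-\rho_n}$ for $t\le1$, and $|g_0|\le C\sum_{j\neq k}e^{-\Phi_{jk}}$ for $t\ge1$. Hence $\mathcal U\cap S\subset\D(g_0)$, and Lemma~\ref{le:D}~(iii) applies to all the spacelike weights of $\mathcal U\cap S$.

Let us describe $S_{jk}$. Let $\gamma=\gamma_{jk}>1$ be the Lorentz factor of the relative velocity of $r_j$ and $r_k$, and $c=c_{jk}=\sqrt{\gamma^2-1}$. Write $X=(z_k\bu_j+z_j\bu_k)/c+X_\perp$, where $X_\perp$ is Lorentz orthogonal to $\bu_j$ and $\bu_k$. The Lorentz form is Euclidean on this orthogonal, and
\[
\rho_j^2=z_j^2+|X_\perp|^2,\quad\rho_k^2=z_k^2+|X_\perp|^2,\quad a\cdot X=p_1Az_j+Bz_k+a_\perp\cdot X_\perp,
\]
where $A=s_k(a)/(p_1c)$ and $B=s_j(a)/c$. So $S_{jk}$ is defined by
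\begin{equation}\label{Sjk}
|A|<1,\qquad|B|<1,\qquad|a_\perp|<p_1\sqrt{1-A^2}+\sqrt{1-B^2}.
\end{equation}
Moreover, $\la a,a\ra=|a_\perp|^2+p_1^2A^2+B^2-2\gamma p_1AB$. When $\la a,a\ra=1$, the last inequality in \eqref{Sjk} thus reads
\begin{equation}\label{third}
\gamma AB-\frac{p_1}2<\sqrt{(1-A^2)(1-B^2)}.
\end{equation}
Equality in \eqref{third} implies $F_{jk}(a)=0$, where
\[
F_{jk}=c^2A^2B^2+A^2+B^2-\gamma p_1AB+\frac{p_1^2}4-1.
\]
On $\mathcal U\cap\overline S$, we have $B>0$ and $0<A\le1/p_1<1$, because $s_k\le c$ on $\overline{S_{kj}}$. Therefore, if $a\in\mathcal U\cap\overline S\cap\partial S_{jk}$ and $\la a,a\ra=1$, then $s_j(a)=c_{jk}$ or $F_{jk}(a)=0$.

The polynomial $F_{jk}$ is irreducible. Indeed, as a quadratic polynomial in $A$, it has coprime coefficients, and its discriminant $(1-B^2)(4c^2B^2+4-p_1^2)$ is not a square. Its top degree part is a multiple of $s_j^2s_k^2$, which determines $\{j,k\}$. Since $p_1\ne1$, its quadratic part distinguishes $(j,k)$ from $(k,j)$. So no two of the $F_{jk}$ are proportional.

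\smallskip

\emph{Step 2. Choice of a boundary point.} Let
\[
\Sigma=\{a=(\sigma,\xi):\ \la a,a\ra=1,\ \xi_d>0\},
\]
with coordinates $(\sigma,\xi_1,\dots,\xi_{d-1})$. As $\beta_{n,d}=0$, the $s_n$ are linear forms in these coordinates. Consider in $\Sigma$ the finite family of hypersurfaces made of the spectral hyperplanes, the hyperplanes $\{s_j=c_{jk}\}$, and the sets $\{F_{jk}=0\}$. Let $\mathcal Z$ be the union of the intersections of two distinct members of this family. By Step~1, $\mathcal Z$ is a closed algebraic set of codimension at least two.

By \eqref{inU}, the arc $a^\vartheta=(0,\sin\vartheta\,e_1+\cos\vartheta\,e_d)$, $0<\vartheta<\pi/2$, lies in $\Sigma\cap\mathcal U$. Let $\Sigma_0$ be the component of $\Sigma\cap\mathcal U$ which contains it. Since $\rho_n\ge|x_d|$, we have $(0,e_d)\in S$. So for $\vartheta$ small, the segment $(0,a^\vartheta]$ lies in $\mathcal U\cap S$ and meets no spectral hyperplane. By Lemma~\ref{le:D}~(iii), $a^\vartheta\in D\cap S$. On the other hand, for $\vartheta$ close to $\pi/2$, we have $s_1(a^\vartheta)>c_{12}$ because $\beta_{2,1}>0$, and so $a^\vartheta\notin\overline S$.

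Since $\Sigma_0\setminus\mathcal Z$ is connected and dense in $\Sigma_0$, it contains a point $a_*\in\partial(D\cap S)$. By Lemma~\ref{le:D}~(iii), $a_*\notin S$. So $a_*\in\partial S$, and $a_*$ lies on exactly one hypersurface of our family. Let $O^-$ be the intersection of $S$ with a small ball centered at $a_*$. A spectral hyperplane through $a_*$, if there is one, is of the form $\{s_j=c_{jk}\}$ and does not meet $S$. So the convex set $O^-$ meets $D$ and no spectral hyperplane. By Lemma~\ref{le:D}~(iii) again,
\[
O^-\subset D\cap\D(g_0).
\]
We distinguish two cases.

\smallskip

\emph{Step 3. The case $s_j(a_*)=c_{jk}$ for some $j\neq k$.} Let $c=s_j(a_*)$, $\gamma=\mu(c)$, and $\mathcal K=\{n\in I^+\setminus\{j\}:c_{jn}=c\}$. For the other indices $n\in I^+\setminus\{j\}$, we have $c_{jn}>c$. As $a_*\notin\mathcal Z$, all the inequalities \eqref{Sjk} other than $s_j<c$ hold strictly at $a_*$. Thus $S=\{s_j<c\}$ near $a_*$.

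In a rest frame $(\tau,y)$ of $r_j$, write $a_*=(c,\eta_*)$ and $\bu_n=(\gamma,-c\theta_n)$ for $n\in\mathcal K$. Then $s_n(a_*)=c(\gamma-\eta_*\cdot\theta_n)$. For the pair $(j,n)$, \eqref{third} with $B=1$ becomes $|\eta_*-\gamma\theta_n|<p_1$. So \eqref{cap} holds.

By \eqref{normal}, the only possible critical direction at $a_*$ of $h$, $g_0$ and $V_jr_n$ ($n\in\mathcal K$) is $\bu_j$. For $|X|$ large in a narrow cone around $\bu_j$, since $p>2$,
\[
\Big|g_0-V_j\sum_{n\in\mathcal K}r_n\Big|\le C\sum_{n\in\mathcal K}e^{-2\rho_n}+C\sum_{n\in I^+\setminus(\mathcal K\cup\{j\})}e^{-\rho_n}.
\]
As $\rho_n(\bu_j)=c_{jn}$, the direction $\bu_j$ is not critical for this difference. With Lemma~\ref{le:D}~(i), we obtain
\[
(\opP-V_j)h=\mathbf 1_{\tau>0}V_j\sum_{n\in\mathcal K}r_n+g_1,\qquad a_*\in\D_{2_*}(g_1).
\]
This contradicts Proposition~\ref{pr:tail}~(B).

\smallskip

\emph{Step 4. The case $F_{jk}(a_*)=0$ for some $j\ne k$.} Now $a_*\in S_{lm}$ for all $(l,m)\ne(j,k)$. For the pair $(j,k)$, we have $0<A,B<1$, and equality holds in \eqref{third}. Near $a_*$, the boundary of $S$ is smooth. With $\theta=a_\perp/|a_\perp|$, its outer normal $X_*$ is given by
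\[
X_\perp=\theta,\qquad z_j=\frac A{\sqrt{1-A^2}},\qquad z_k=\frac B{\sqrt{1-B^2}}.
\]
It satisfies $a_*\cdot X_*=\Phi_{jk}(X_*)$, so its time component is positive, since $a_*\in\mathcal U$. In suitable rest frames of $r_j$ and $r_k$, the spatial directions of $X_*$ are
\[
\omega_j=(A,\sqrt{1-A^2}\,\theta),\qquad\omega_k=(B,\sqrt{1-B^2}\,\theta).
\]
Both partial derivatives of $\gamma AB-\sqrt{(1-A^2)(1-B^2)}$ are positive. Hence $\Sigma$ is transverse to $\partial S$ at $a_*$, and each of $\omega_j$, $\omega_k$ is a local coordinate on $\Sigma\cap\partial S$. By \eqref{farnz}, after moving $a_*$ slightly in $\Sigma\cap\partial S$, we may assume that the leading coefficients in \eqref{far} of $r_j$ at $\omega_j$ and of $r_k$ at $\omega_k$ are nonzero.

At $X_*$, we have $\Phi_{jk}<\Phi_{kj}$, and $\Phi_{jk}<\Phi_{jl}$ for $l\in I^+\setminus\{j,k\}$. Since $p_1>1$, this gives $0<\rho_j<\rho_k<\rho_l$ at $X_*$. Therefore, in a narrow cone around $X_*$, as $|X|\to\infty$,
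\[
g_0=f'(r_j)r_k\,(1+o(1)).
\]
In particular, for large $|X|$ in this cone, $g_0$ has a constant sign and
\begin{equation}\label{lower}
|g_0|\gtrsim|X|^{-p(d-1)/2}e^{-\Phi_{jk}(X)}.
\end{equation}

By \eqref{normal}, $X_*$ is the only possible critical direction of $h$ and $g_0$ at $a_*$. It is not the direction of any $\bu_n$, $n\in I^+$. By Lemma~\ref{le:D}~(i), $\widehat{Wh}$ is holomorphic near $a_*$. On $\Sigma\cap O^-$, we have $\hat g_0+\widehat{Wh}=\pp\hat h=0$. So Lemma~\ref{le:P} applies to $g_0$, along a curve of $\Sigma$ which leaves $S$ transversally at $a_*$. It gives $|X|^me^{a_*\cdot X}g_0\in L^1$ for all $m$. But $\Phi_{jk}(X)-a_*\cdot X$ is bounded within distance $1$ of the half-line $\R_+X_*$, so this contradicts \eqref{lower}. The proof of Theorem~\ref{th:2} is complete.\qed

\end{document}
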